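\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\WW}{\mathbb W}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Perf}{\operatorname{Perf}}
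\newcommand{\cone}{\operatorname{cone}}\newcommand{\fib}{\operatorname{fib}}
\newcommand{\colim}{\operatorname{colim}}\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\wt}{\widetilde}

\title[Phantoms and non-constructible collections]{Phantoms and non-constructible exceptional collections on Grassmannians and products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the braid group does not act transitively on full exceptional collections on the Grassmannian $G(k,n)$ when $k$ and $n-k$ are large, and that the derived category of such a Grassmannian contains a phantom. The same holds for every product of sufficiently many projective spaces, for example for $(\PP^1)^N$. The proof treats the space $V=H^0(\PP^1,\cO(1))$ as a formal variable. It rests on an embedding theorem for categories that depend on $V$ and vanish at $V=0$.
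\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the classification of semiorthogonal decompositions of the derived category $D(X)=D^b(\operatorname{Coh}X)$ for the most familiar homogeneous spaces $X$. The braid group acts by mutations on full exceptional collections in $D(X)$, taken up to shifts. Bondal and Polishchuk \cite{BP} conjectured that there is only one orbit; in \cite{Po} this property is called \emph{constructibility}. A related expectation (see \cite[Rem.~1.7]{KP} and \cite{Pi}) is that a homogeneous space carries no \emph{phantoms}, i.e., no nonzero admissible subcategories with trivial Grothendieck group.

Both statements hold for del Pezzo surfaces (\cite{KO}, \cite{Pi}), and both fail in general. The first phantoms were found in \cite{BGKS} and \cite{GO}, and Krah \cite{Kr} found one on the plane blown up in ten points. Constructibility was disproved for gentle algebras by Chang, Haiden and Schroll \cite{CHS}, and for certain blown-up threefolds by Nordskova \cite{No} and by Ouchi and Yoshida \cite{OY}; further positive cases are listed in \cite{No}. Eliseev \cite{El} disproved its numerical version for $\PP^4$ and $\PP^6$, using bases that do not come from exceptional objects. These results leave both questions open for homogeneous spaces.

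There is a reason to expect Grassmannians and products of projective spaces to behave especially well. Polishchuk \cite{Po} showed that on these varieties every exceptional collection is orthonormal for the equivariant Euler form, evaluated at a suitable torus element $t_0$ of finite order. In particular, they have no exceptional pair with a one-dimensional space of morphisms. So one cannot build arbitrary categories inside $D(X)$ by gluing, as is done for iterated projective bundles in \cite{Or}.

For $X=(\PP^1)^N$ the element $t_0$ has trace zero on the space $V=H^0(\PP^1,\cO(1))$ of each factor. Our main observation is that the obstruction disappears for categories which themselves vanish when $V$ is set to zero. This leads to the following result.

\begin{thm}\label{main-thm}
There is an integer $N$ with the following property. Let $X$ be a product of at least $N$ complex projective spaces of positive dimensions, or a Grassmannian $G(k,n)$ with $k\ge N$ and $n-k\ge N$. Then

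\noindent (i) $D(X)$ contains a phantom;

\noindent (ii) $D(X)$ has a full exceptional collection, one of whose members is not isomorphic to a shift of its complex conjugate. This collection cannot be obtained from the standard one by mutations, shifts and autoequivalences.
\end{thm}

\noindent{\bf Remarks.}
1. The standard collections are those of Beilinson \cite{Be} and Kapranov \cite{Ka}. They are defined over $\Q$, hence so are all their mutations. The idea of separating orbits by a symmetry comes from \cite{CHS}, and its Galois version from \cite{No} and \cite{OY}.

\noindent 2. We do not compute $N$. The proof says nothing about a single projective space or a quadric, and it does not show that our phantoms are orthogonal complements of exceptional collections.
\medskip

Complex conjugation can be replaced by the conjugation of any quadratic field, which gives the following.

\begin{cor}\label{orbit-cor}
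Given $m$, the integer $N$ can be chosen so that for every $X$ as above the full exceptional collections in $D(X)$ form at least $m$ classes under mutations, shifts and autoequivalences.
\end{cor}

To treat $V$ as a variable we use the linear $2$-category $\cN$ freely generated by a $1$-morphism $V=V_0$ and its iterated adjoints $V_j$, $j\in\Z$. The universal form of $D(\PP^1)$ is an $\cN$-module $\cK$, and that of $D((\PP^1)^I)$ is the module $\cK_I=\cK^{\otimes I}$ over $\cN_I=\cN^{\otimes I}$. We call an $\cN$-module $\cA$ \emph{negligible} if each of its objects is a finite extension of objects of the form $zV_j$. We write $\cA_I$ for the $\cN_I$-module obtained from $\cA$ by substituting for $V$ the product of all the variables.

\begin{thm}\label{emb-thm}
Let $\cA$ be a finitely presented negligible $\cN$-module with $K_0(\cA)=0$. Then $\cA_I$ is a Verdier quotient of $\cK_I$ for some finite nonempty set $I$.
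\end{thm}

Here is the mechanism. With the help of new factors $\PP^1$ one can attach any cell to a quotient of $\cK_I$. The price is that one end of the cell gets freely divided by the product $W$ of the new variables; in algebraic terms, one adjoins matrix units as in \cite{Ber}. If that end is already divisible by $V$, and $V$ is specialized to a product containing $W$, then the two divisions can be identified. The identification needs one more cell, but a simpler one, and the process terminates.

Theorem \ref{emb-thm} is proved in section \ref{emb-sec}. In section \ref{appl-sec} we construct a nonzero proper module satisfying its assumptions, starting from Krah's phantom, and deduce Theorem \ref{main-thm}. Our use of finite cell categories together with Thomason's theorem follows Efimov \cite{Ef}, who embedded arbitrary smooth proper phantoms into abstract categories with full exceptional collections.

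\medskip
\noindent{\it Notations and conventions}.
Until the last step we work over $\Q$. Linear categories are small pretriangulated dg categories, viewed as stable $\infty$-categories. All $\Hom$'s, colimits and universal properties are derived, and $\fib=\cone[-1]$. We never add direct summands: ``generated'' means generated by shifts and cones, and tensor products and Verdier quotients are not idempotent completed. We use Thomason's theorem \cite{Th} in the following form: if $K_0(\cC)=0$ then a triangulated subcategory with thick closure $\cC$ is equal to $\cC$. A \emph{quotient} always means a Verdier quotient.

\section{Quotients of Kronecker modules and the proof of Theorem \ref{emb-thm}}\label{emb-sec}

By a \emph{base} we mean a $2$-category $\cR$ enriched in linear categories, with finitely many objects, called \emph{sorts}. We compose $1$-morphisms from left to right. An \emph{$\cR$-module} $\cC$ consists of a linear category for each sort, with a right action $x\mapsto xM$ of $1$-morphisms. Submodules are full.

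The base is \emph{rigid} if all $1$-morphisms have both adjoints. Over a rigid base, adjoints of linear functors are linear. There are internal Homs $[x,y]$, which are ind-objects of $\cR$, with
$$\Hom(xM,y)=\Hom(M,[x,y]),\qquad [xM,yM']=M^\vee[x,y]M',$$
where $M^\vee$ is one of the adjoints of $M$. A module is determined by the enriched category of internal Homs between its generators, and a change of base acts by applying the given $2$-functor to these. A module is \emph{proper} if all $[x,y]$ lie in $\cR$.

Exceptional collections in proper modules are defined using $[\cdot,\cdot]$. The basic facts about them (\cite{BK}) hold with the usual proofs: one can mutate, and linear functionals on a module with a full exceptional collection are representable. In particular, a proper quotient of such a module embeds into it by the right adjoint of the projection.

We use three \emph{elementary steps}, each defined by its universal property:
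\begin{itemize}
\item adjoining a free object;
\item attaching a \emph{cell} along a morphism $f$, i.e., adjoining a nullhomotopy of $f$;
\item killing an object, i.e., taking the quotient by the submodule it generates.
\end{itemize}
The source and the target of $f$ are the \emph{ends} of the cell. A cell along a zero morphism is a free arrow. A module is \emph{finitely presented} if it is obtained from zero by finitely many elementary steps.

A \emph{finite bimodule} $N$ on $\cC$ is an object of $\cC\otimes_\cR\cC^{op}$, i.e., a finite extension of bimodules $x[y,\cdot]$. Freely adjoining $x[y,\cdot]$ means adjoining a free arrow $x\to y$, and freely adjoining $N$ amounts to attaching finitely many cells. The new internal Homs are given by the tensor algebra of $N$. Suppose that $\cC$ is proper and that all the $x$'s lie in a submodule $\cG$ and all the $y$'s in a submodule $\cH$, with $[\cG,\cH]=[\cH,\cG]=0$. Then $N^2=0$, so the new module is proper, with internal Homs
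\begin{equation}\label{glue-eq}
[z,z']\oplus[z,Nz'].
\end{equation}
We call this \emph{gluing} $\cG$ to $\cH$ by $N$.

\begin{lem}\label{tietze-lem}
Let $\cB\to\cA$ be a linear functor between finitely presented modules, whose image contains the objects adjoined in a presentation of $\cA$. Then $\cA$ is obtained from $\cB$ by finitely many cells and killings.
\end{lem}

\begin{proof}
We first claim that if $\cA'$ is obtained from $\cA$ by elementary steps, then every retraction $r:\cA'\to\cA$ is a composition of cells and killings. For a new object $x$, adjoin an arrow $x\to r(x)$ and kill its cone. For a cell, $r$ trivializes the attaching map, so the cell is a free arrow sent to zero by $r$; attach a cell along this arrow. For a killing, $r$ is an equivalence. For a sequence $\cA\to\cA_1\to\cA'$, push out along $\cA_1\to\cA$ and use induction on the number of steps.

Now let $\cC$ be the free module on the generators of $\cA$, and lift $\cC\to\cA$ to $\cC\to\cB$. The latter is a composition of elementary steps: adjoin a presentation of $\cB$, and then isomorphisms between the generators of $\cC$ and their images. Put $\cA'=\cA\sqcup_\cC\cB$. Then $\cB\to\cA'$ consists of cells and killings, and by the claim so does $\cA'\to\cA$.
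\end{proof}

Let $\cN$ be the base with sorts $0,1$, freely generated by $V_0:0\to1$ subject to the existence of all iterated adjoints. It is built from copies of the free adjunction of \cite{RV}. We number the adjoints so that
$$\Hom(xV_j,y)=\Hom(x,yV_{j+1}).$$
Thus $V_j$ goes from the sort $j$ to the sort $j+1$ (modulo $2$), with units $1\to V_jV_{j+1}$ and counits $V_{j+1}V_j\to1$. The base $\cN$ is rigid and is generated by words in the $V_j$. For a finite set $J$ let $W_j=\boxtimes_{i\in J}V_j\in\cN_J$. The substitution $V_j\mapsto W_j$ defines a $2$-functor $\cN\to\cN_J$, and $\cA_J$ is the corresponding base change of $\cA$.

The \emph{Kronecker module} $\cK$ is freely generated by objects $\cO(0),\cO(1)$ of sorts $0,1$ and an arrow $\cO(0)V_0\to\cO(1)$. Mutations give objects $\cO(a)$, $a\in\Z$, such that $(\cO(a),\cO(a+1))$ is a full exceptional pair with internal Hom $V_a$. Hence $\cK$ is invariant under the automorphism $V_j\mapsto V_{j+1}$ of $\cN$. The module $\cK_J$ has the full exceptional collection $(\cO_S)_{S\subset J}$. Here $[\cO_S,\cO_{S'}]$ is the product $V_{S'\setminus S}$ of the variables in $S'\setminus S$ if $S\subset S'$, and is zero otherwise.

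\bigskip
{\it Gluing inside a Kronecker power}
\medskip

Fix a finite nonempty set $I$. On $\cK$ consider the functors
$$R_a=\cO(a)[\cO(a),\cdot],\qquad L_a=\cone(R_a\to1)\quad(a\in\Z),\qquad L_*=1.$$
A \emph{labelled poset} is a finite poset $\Pi$ with a map $v\mapsto(a_i(v))\in(\Z\sqcup\{*\})^I$. Put $L_v=\boxtimes_iL_{a_i(v)}$ and $R_v=\fib(1\to L_v)$. Then $L_v$ is the projection of $\cK_I$ onto the right orthogonal of a part of a full exceptional collection.

Embed $\Pi$ into a finite poset $\hat\Pi$ whose least and greatest elements have trivial label $(*,\dots,*)$, giving the trivial label to all new elements. Call a diagram $F:\hat\Pi^{op}\to\cK_I$ \emph{local} if $F(v)$ lies in the image of $L_v$ for all $v$. For $e\in\cK_I$ let $e_v$ be the diagram equal to $e$ on $\{u\le v\}$ and to zero elsewhere. The local diagrams form the right orthogonal of the $e_v$ with $L_ve=0$. The projection of the constant diagram $q$ to local diagrams is the bar complex
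\begin{equation}\label{bar-eq}
F_\Pi(u)=\Tot\Bigl(\bigoplus_{u\le v_1<\dots<v_k,\ k\ge0}R_{v_1}\cdots R_{v_k}q\Bigr).
\end{equation}
Indeed, $F_\Pi(u)$ is obtained by applying $L_u$ to the part with $u<v_1$, and $F_\Pi/q$ is an extension of diagrams $e_{v_1}$ with $L_{v_1}e=0$. Let $\Phi_\Pi(q)$ be the value of $F_\Pi$ at the least element; it does not depend on $\hat\Pi$. By the universal property, $\Phi_\Pi$ is functorial for monotone maps preserving labels.

Let $\WW$ be the category of finite words in the alphabet $\Z$, with insertions of letters as morphisms. The units $1\to L_a$ define a monoidal functor $(a_1\dots a_k)\mapsto L_{a_1}\cdots L_{a_k}$. Taking exterior products, we get a functor $w\mapsto L_w$ from $\WW^I$ to linear endofunctors of $\cK_I$. Since $L_0L_1=0$, we can fix $\zeta\in\WW^I$ with $L_\zeta=0$.

\begin{lem}\label{poset-lem}
For every finite poset $\Gamma$ and every functor $w:\Gamma\to\WW^I$ there is a labelled poset $\Pi$ with $\Phi_\Pi\simeq(\colim_\Gamma L_w)[1]$.
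\end{lem}

\begin{proof}
For $w=(w_i)\in\WW^I$ let $P(w)$ be the product of the labelled chains $*w_i*$. Then $\Phi_{P(w)}=L_w$, functorially in $w$. For one chain this is \eqref{bar-eq}, and the projection for a product is the tensor product of the projections.

Next, let $r:\Pi\to\Pi'\subset\Pi$ be a monotone retraction that preserves labels and satisfies $r(v)\ge v$. Then $r^*$ preserves local diagrams and sends $e_v$ to $e_v$ for $v\in\Pi'$. Hence $\Phi_\Pi\simeq\Phi_{\Pi'}$.

Assume first that $\Gamma$ is contractible. Let $\Pi$ be the set of pairs $(\gamma,p)$ with $p\in P(w(\gamma))$, labelled by $p$. Put $(\gamma,p)\le(\gamma',p')$ if $\gamma\le\gamma'$ and the image of $p$ is $\le p'$. The part $\Pi_{\le\gamma}$ retracts as above onto $P(w(\gamma))$. For each chain in $\Pi$, including the empty one, the set of $\gamma$ such that $\Pi_{\le\gamma}$ contains it is contractible. So \eqref{bar-eq} gives
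$$\Phi_\Pi=\colim_\gamma\Phi_{\Pi_{\le\gamma}}=\colim_\Gamma L_w.$$

For arbitrary $\Gamma$ take the poset $\Gamma\times\{-,0,+\}$, where $0<\pm$, and add an element $c$ below $\Gamma\times\{-\}$. The result is contractible. Assign the word $w(\gamma)$ to $(\gamma,0)$, the word $w(\gamma)\zeta$ to $(\gamma,\pm)$, and $\zeta$ to $c$. The new colimit is the pushout of $0\leftarrow\colim_\Gamma L_w\to0$.
\end{proof}

\begin{lem}\label{all-lem}
Up to a shift, every linear endofunctor of $\cK_I$ has the form $\colim_\Gamma L_w$.
\end{lem}

\begin{proof}
Let $\cL$ be the linear category freely generated by $\WW$. We have a monoidal functor $\theta:\cL\to\End(\cK)$, and we put $\bar\cL=\cL/\ker\theta$. We claim that $\bar\cL\to\End(\cK)$ has an exact section.

Write $R_a=\fib(1\to L_a)$ also in $\bar\cL$. Since $\theta$ is conservative on $\bar\cL$, we have there
$$R_aL_a=L_aR_a=R_{a+1}R_a=L_aL_{a+1}=0.$$
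So the left multiplications by $L_{a+1}$ and by $R_a$ are the left and the right adjoint projections onto the same subcategory $R_a\bar\cL$. Therefore $L_{a+1}$ is left adjoint to $R_a$. Taking cones we see that all generators have both adjoints, so $\bar\cL$ is rigid. The base with sorts $0,1$ and with morphism categories $R_a\bar\cL R_b$ is rigid as well: compose the adjoints in $\bar\cL$ with the above projections.

Hence $\cN$ maps to this base by $V_0\mapsto R_0R_1$. The morphisms $R_0R_1\to R_1$ and $R_0R_1\to R_0$ define $\cN$-linear functors $\cK\to(\bar\cL R_a)_{a=0,1}$ and $\cK^{op}\to(R_a\bar\cL)_{a=0,1}$. Their product is a functor
$$\End(\cK)=\cK\otimes_\cN\cK^{op}\to\bar\cL.$$
It is a section, because $\theta$ sends all the chosen data to the universal ones.

Since $\cL^{\otimes I}\to\bar\cL^{\otimes I}$ is a quotient, it follows that the functor $\theta:\cL^{\otimes I}\to\End(\cK_I)$ is essentially surjective. Now $\cL^{\otimes I}$ is the category of finite complexes of presheaves of $\Q$-vector spaces on $\WW^I$. The rationalization of the sphere spectrum is $\Q$. So, clearing denominators cell by cell, we can lift any such complex to a finite presheaf of spectra. After enough suspensions all the attaching maps come from maps of spaces. Thus, up to a shift, our complex is the relative chain complex of a map $Z'\to Z$ of finite presheaves of spaces.

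Let $Z'\zeta$ be obtained from $Z'$ by appending $\zeta$ to every word. Then $\theta(Z'\zeta)=0$, so the image of our complex is $\theta(Z\sqcup_{Z'}Z'\zeta)$. Finally, a finite presheaf of spaces is a colimit of representable ones over a finite simplicial set, and hence over a finite poset (see \cite[4.2.3]{Lu}).
\end{proof}

For an $\cN_I$-module $\cP$ and a set $J$ of new variables, let $\cP^{(s)}$ denote the tensor product of $\cP$ with the free $\cN_J$-module on one object of sort $(s,\dots,s)$, where $s$ is taken modulo $2$. If $\cP$ is a quotient of $\cK_I$ then $\cP^{(s)}$ is a quotient of $\cK_{I\sqcup J}$. For a finite bimodule $\Phi$ made of arrows $p\to q$, the bimodule $\Phi\boxtimes W_j$ is made of the corresponding arrows $pW_j\to q$.

\begin{prop}\label{glue-prop}
For every linear endofunctor $\Phi$ of $\cK_I$ there is a finite nonempty set $J$ such that the gluing of $\cK_I^{(0)}$ to $\cK_I^{(1)}$ by $\Phi\boxtimes W_0$ is generated by a part of a full exceptional collection in $\cK_{I\sqcup J}$.
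\end{prop}

\begin{proof}
A shift of $\Phi$ does not change the gluing, so by the two Lemmas we can assume that $\Phi=\Phi_\Pi$. Take for $\hat\Pi$ the poset of all subsets of a set $J$, embedding $\Pi$ so that it misses $\emptyset$ and $J$. Consider the functor $\Delta$ from diagrams on $\hat\Pi$ to $\cK_{I\sqcup J}$ given by $e_S\mapsto e\boxtimes\cO_SV_{J\setminus S}$. It satisfies
$$[p\boxtimes\cO_S,\Delta F]=[p,F(S)]\boxtimes V_{J\setminus S}.$$
The objects $e\boxtimes\cO_v$ with $v\in\Pi$ and $L_ve=0$ generate the same submodule as a part of a full exceptional collection. Project the remaining members to its right orthogonal. This does not change the objects $p\boxtimes\cO_\emptyset$. By the displayed formula it sends $q\boxtimes\cO_J=\Delta(q)$ to $\Delta F_\Pi$. The same formula shows that the projected members over $\emptyset$ and $J$ generate the required gluing.
\end{proof}

To \emph{divide} an object $x$ by $W_j$ means to adjoin an object $x_1$ and an isomorphism $x_1W_j\simeq x$.

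\begin{cor}\label{cost-cor}
Let $\cP$ and $\cQ$ be quotients of $\cK_I$, and let $j\in\Z$.

\noindent (i) Let $\Phi$ be a finite bimodule made of arrows from $\cP$ to $\cQ$. Then for some $J$, adjoining $\Phi\boxtimes W_j$ to $\cP^{(j)}\times\cQ^{(j+1)}$ gives a quotient of $\cK_{I\sqcup J}$.

\noindent (ii) Let $\cP'$ be obtained from $\cP$ by adjoining an object $x$, or by attaching a cell with an end $x$. Then for some $J$, dividing $x$ by $W_j$ in $\cP'^{(j+1)}$ gives a quotient of $\cK_{I\sqcup J}$.
\end{cor}

\begin{proof}
(i) By the symmetry $V_j\mapsto V_{j+1}$ we can assume that $j=0$. Lift $\Phi$ to a finite bimodule over $\cK_I$ and apply Proposition \ref{glue-prop}. The resulting gluing is admissible, so it is a quotient of $\cK_{I\sqcup J}$. It remains to kill the kernels of the projections to $\cP$ and $\cQ$.

(ii) Apply (i) with one of the two modules free, and with $j$ or $j-1$. We see that for any $G\in\cP$ we may adjoin a free object $x_1$ together with a free arrow $x_1W_j\to G$, or with a free arrow $G\to x_1W_j$. For a new object take $G=0$. For a cell along $f:x\to y$ take an arrow $x_1W_j\to\fib(f)$, and invert its composition with $\fib(f)\to x$. This divides $x$ and adjoins a section of $\fib(f)\to x$, which is the same as a nullhomotopy of $f$. For $f:y\to x$ argue dually with $\cone(f)$.
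\end{proof}

\bigskip
{\it Removing the divisions}
\medskip

We keep the base $\cN_I$ and introduce the adjoints of one more variable $V$, one at a time. For $0\le h\le\infty$, an \emph{$h$-system} is a pair of $\cN_I$-modules $\cC=(\cC_0,\cC_1)$ with a linear functor $V_0:\cC_0\to\cC_1$ that has iterated right adjoints $V_1,\dots,V_h$. Morphisms of $h$-systems have to commute with these functors. A \emph{$(-1)$-system} is a pair of modules with a bimodule $\Phi(p,q)$, whose elements we think of as arrows $pV_0\to q$. The forgetful functor from $h$-systems to $(h-1)$-systems has a left adjoint $\Lambda$. Elementary steps are defined for systems by the same universal properties, so they commute with $\Lambda$.

A $(-1)$-system is \emph{good} if both modules are quotients of $\cK_I$ and $\Phi$ is finite. For $h\ge0$, an $h$-system is \emph{good} if it is a quotient of the $h$-system freely generated by a good $(-1)$-system.

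The substitution $V=WV'$ turns a system over $\cN_{I\sqcup J}$ with variable $V'$ into a system over $\cN_I$; one takes the $J$-sort $(s,\dots,s)$ in $\cC_s$. We denote the left adjoint operation by $\cC\mapsto\cC^J$ and call it \emph{splitting off} $J$. It commutes with $\Lambda$ and with elementary steps. It sends $(\cP,\cQ,\Phi)$ to $(\cP^{(0)},\cQ^{(1)},\Phi\boxtimes W_0)$, so it preserves good systems. Note that an object $zV_j$ becomes $(zW_j)V'_j$.

\begin{prop}\label{cell-prop}
Let $\cB$ be a good $h$-system, where $-1\le h<\infty$.

\noindent (i) Let $\cB'$ be obtained from $\cB$ by adjoining an object $x$, or by attaching a cell with an end $x$. Let $j$ be an integer such that $x$ lies in the module numbered $j+1$ modulo $2$. Then for some $J$ and some subset of $J$ with product $W$, dividing $x$ by $W_j$ in $\cB'^J$ gives a good system.

\noindent (ii) Let $\cB'$ be obtained by attaching a cell with an end of the form $zV_j$, $0\le j\le h$ (for $h=-1$, a cell along an element of $\Phi$). Then $\cB'^J$ is good for some $J$.
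\end{prop}

\begin{proof}
For $h=-1$, part (i) is Corollary \ref{cost-cor}(ii), and part (ii) is clear. We proceed by induction. Let $h\ge1$; the changes for $h=0$ are given at the end. Write $\cB$ as a quotient of $\Lambda\cC$, where $\cC$ is a good $(h-1)$-system.

{\it Step 1: a description of $\Lambda\cC$.} Starting from $\cC$, consider the following two moves on $(h-1)$-systems.

(a) For an object $b$ of the appropriate sort, adjoin an object $y$ and a free arrow $\epsilon:yV_{h-1}\to b$.

(b) For a triple $(b,y,\epsilon)$ produced by (a) and an object $a$, kill a class in the fibre of
$$\Hom(a,y)\to\Hom(aV_{h-1},b).$$
This takes two cells: one with target $y$, and then one whose source is a shift of $aV_{h-1}$.

Consider the space of morphisms to a given $h$-system that send every $\epsilon$ to a counit of the adjunction between $V_{h-1}$ and $V_h$. Neither move changes this space. If we perform all possible moves repeatedly, then in the colimit $V_{h-1}$ has a right adjoint, with counits $\epsilon$. So this colimit is $\Lambda\cC$. Consequently, every morphism of $\Lambda\cC$ comes from a system $\cC'$ obtained by finitely many moves, and $\Lambda\cC$ is the quotient of $\Lambda\cC'$ by the cones of the maps $y\to bV_h$.

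{\it Step 2: performing the moves.} The morphism of $\cB$ along which we attach a cell lifts to $\Lambda\cC$, with a prescribed lift of the distinguished end. Hence it lifts to some $\cC'$. In case (ii) with $j<h$ the lifted end still has the form $zV_j$. In case (ii) with $j=h$ we arrange that it is one of the objects $y$. Let $\cC''$ be the result of performing the required step on $\cC'$. Then $\cB'$ is a quotient of $\Lambda\cC''$.

Apart from the last step in case (i), each step from $\cC$ to $\cC''$ adjoins some $y$, or attaches a cell with an end $y$, or attaches a cell with an end $zV_j$, $j<h$. We apply the induction hypothesis to these steps in turn, using part (i) with index $h$ for the first two kinds. We find that $\cC''^J$ becomes a good $(h-1)$-system after finitely many divisions. One of them, in case (i), is the required division of $x$. The others have the form $y_1W_h\simeq y$, where $W$ is the product of some of the variables in $J$.

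{\it Step 3: cancelling a division.} Consider one division $y_1W_h\simeq y$. Write $V=UWV'$, where $V'$ is the current variable and $U$ is the product of the other variables split off so far. In $\cB'^J$ we have $y=zW_h$ with $z=bU_hV'_h$. So the division adjoins an object $y_1$ and an invertible morphism $\varphi:y_1W_h\to zW_h$. To give $\varphi$ is the same as to give a morphism $y_1W_hW_{h-1}\to z$.

Put $C=\fib(W_hW_{h-1}\to1)$. To our good $(h-1)$-system we attach a cell along the composition
$$y_1C\,U_{h-1}V'_{h-1}\to y_1W_hW_{h-1}U_{h-1}V'_{h-1}\simeq yV_{h-1}\xrightarrow{\ \epsilon\ }b.$$
By part (ii) for $h-1$ the result is good after splitting off more variables, and no new division appears. In the quotient $h$-system the new cell is, by adjunction, a nullhomotopy of $y_1C\to z$. So it replaces the datum $\varphi$ by a morphism $\psi:y_1\to z$ with $\varphi=\psi W_h$. Now kill the cone of $\psi$. The pair $(y_1,\psi)$ becomes a contractible choice, and the division has disappeared. Treating the divisions one by one, we obtain (i) and (ii).

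{\it The case $h=0$.} Here move (a) adjoins, for $a\in\cC_0$, an object $y\in\cC_1$ and an element $\epsilon\in\Phi(a,y)$. Move (b) kills a class in the fibre of $\Hom(y,b)\to\Phi(a,b)$, by a cell with source $y$ and a cell along an element of $\Phi$. In the colimit $y=aV_0$, and Steps 1 and 2 are unchanged. In Step 3 we have $z=aU_0V'_0$, and the division is an invertible morphism $zW_0\to y_1W_0$. Its adjoint is represented by the element of $\Phi(aU_0,y_1W_0W_1)$ induced by $\epsilon$. Attach a cell along the image of this element in $\Phi(aU_0,y_1\cone(1\to W_0W_1))$. This produces $\psi:z\to y_1$, and we kill its cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{emb-thm}]
Call a cell \emph{divisible} if one of its ends has the form $zV_j$. If an end of a cell is a finite extension of such objects, then the cell is a composition of divisible cells, one for each term of the extension. We first show that $\cA$ is obtained from the free module on one object by divisible cells and killings.

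Since $\cA$ is negligible and finitely presented, it is generated by finitely many objects of sort $0$. By Thomason's theorem their sum $x$ generates $\cA$. By negligibility, $x$ is a finite extension of shifts of objects $xw$, where the $w$'s are nonempty words. Start with the free module on $x$ and build this extension by adjoining free arrows out of the shifts of $xw$. Then adjoin an arrow from the extension to $x$ and kill its cone. We get a module $\cB\to\cA$, using only divisible cells and one killing.

In $\cB$, and in any module obtained from it by cells and killings, every object is a finite extension of objects $zV_j$. So all further cells are compositions of divisible ones. Adjoin free arrows to $\cB$ until its image contains the original generators of $\cA$, and apply Lemma \ref{tietze-lem}. This gives the required presentation.

The presentation is finite, so it involves only finitely many $V_j$. By the symmetry $V_j\mapsto V_{j+2}$, which preserves $\cK$, we can assume that it is a presentation of an $\infty$-system. The free system on $x$ becomes good after splitting off one variable. A morphism in a good $\infty$-system lifts to a good $h$-system for large $h$. So Proposition \ref{cell-prop}(ii) applies to each cell in turn.

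Thus for some $I_0$ the system presenting $\cA$ becomes, after splitting off $I_0$, a quotient of the one generated by a good $(-1)$-system $(\cP,\cQ,\Phi)$ over $\cN_{I_0}$. Choose $J$ as in Corollary \ref{cost-cor}(i) with $j=0$, and substitute the product of the variables in $J$ for the remaining variable $V'$. We find that $\cA_{I_0\sqcup J}$ is a quotient of $\cK_{I_0\sqcup J}$.
\end{proof}

\section{Negligible phantoms and applications}\label{appl-sec}

A \emph{fibre functor} on a base is a $2$-functor $\omega$ to the monoidal category $\Perf(\Q)$. Base change along $\omega$ turns a module $\cC$ into an ordinary linear category $\cC_\omega$.

\begin{prop}\label{seed-prop}
There exists a finitely presented, proper, negligible $\cN$-module $\cA$ with $K_0(\cA)=0$, such that $\cA_\omega\ne0$ for every fibre functor with $\omega(V)\neq0$.
\end{prop}

Krah \cite{Kr} proved that the blow-up of $\PP^2$ in ten general points has an exceptional collection of thirteen line bundles that is not full. His proof uses finitely many vanishings of spaces of sections, so the points can be chosen rational. Let $\cD_0$ be the orthogonal of this collection over $\Q$. It is a nonzero admissible subcategory of a category with a full exceptional collection, and $K_0(\cD_0)=0$.

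Put $\cD=\cD_0\otimes D(\PP^1)$. Let $\cE=\cD\otimes\cD^{op}$ be the rigid monoidal category of endofunctors of $\cD$. It is generated by exterior products, so $K_0(\cE)=0$. We work over the base $\cR=\cN\otimes\cE$. Every $\cR$-module has $K_0=0$, so by Thomason's theorem all submodules and ideals are thick.

Let $\cI\subset\cR$ be the two-sided ideal generated by $V_0$. It contains all $V_j$, since $V_{j\pm1}$ is a retract of $V_{j\pm1}V_jV_{j\pm1}$. By the universal property of $\cN$, the quotient $\cR/\cI$ consists of one copy of $\cE$ for each sort. \emph{Reduction modulo $\cI$} is the base change $\cC\mapsto\cC/\cC\cI$.

The next Lemma corrects an object that is exceptional modulo $\cI$.

\begin{lem}\label{fix-lem}
Let $X,S_1,S_2,\dots$ be pairwise completely orthogonal objects of a proper $\cR$-module. Assume that $\cone(1\to[X,X])\in\cI$. Assume also that the objects $\Sigma_m=[S_m,S_m]$ are conjugate to one another by invertible $1$-morphisms, and that each of them generates the ideal $\cI$. Let $\cG_m$ denote the submodule generated by $X,S_1,\dots,S_m$.

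Then one can successively glue $\cG_{m-1}$ and the submodule generated by $S_m$, in one of the two directions, for $m=1,\dots,l$, so that $\cG_l$ contains an exceptional object isomorphic to $X$ modulo $\cI$.
\end{lem}

\begin{proof}
The objects $S_m$ vanish modulo $\cI$, and hence so do all the gluings. By \eqref{glue-eq} the objects $S_m$ not yet used remain orthogonal to everything already used. Every object of $\cI$ is a finite extension of objects
$$M^\vee\Sigma_mM'=[S_mM,S_mM'],$$
and the class of such objects does not depend on $m$.

{\it Step 1.} Let $a,b\in\cG_{m-1}$, let $y=S_mM$ and $r=S_mM'$, and let $\varphi:[a,b]\to[y,r]$ be a morphism. Glue by a free arrow $y\to a$, and let $a'$ be its cone. Let $b'$ be the pushout of
$$b\leftarrow y[a,b]\to r,$$
where the maps are given by the new arrow and by $\varphi$. By \eqref{glue-eq} we have $[a,b']=[a,b]$ and $[y,b']=[y,r]$, and the arrow $y\to a$ induces $\varphi$. Hence $[a',b']=\fib(\varphi)$.

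Start with $a=b=X$ and remove the terms of $\cone(1\to[X,X])$ one at a time in this way. We obtain objects $X_1$ and $b$, both equal to $X$ modulo $\cI$, with $[X_1,b]=1$. The corresponding morphism $X_1\to b$ is the identity modulo $\cI$. Let $\sigma\to X_1$ be its fibre. Then
\begin{equation}\label{sigma-eq}
1\oplus[X_1,\sigma]\xrightarrow{\ \sim\ }[X_1,X_1].
\end{equation}
Since $\sigma$ vanishes modulo $\cI$, it is a finite extension of objects $\tau\Sigma_mM$, with $\tau$ in the submodule constructed so far. It remains to shorten this extension while preserving \eqref{sigma-eq}.

{\it Step 2.} Let $y=S_m$ be the next unused object. Let $\psi:\sigma\to\tau[y,r]$, with $r=yM$, be the projection to the last term of the extension. For $z$ in the submodule generated by $y$, define $N(z)$ as the pushout of
$$X_1[r,z]\leftarrow\sigma[r,z]\to\tau[y,z],$$
where the second map is $\psi$ followed by composition. Glue by $N$. Let $X_2$ be the fibre of the resulting morphism $X_1\to N(r)\to r$. By \eqref{sigma-eq},
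$$[X_1,r]=[X_1,N(r)]=[r,r]\oplus[X_1,\tau][y,r].$$
The map from $[r,r]$ to this object is the first inclusion. The map from $[X_1,X_1]=1\oplus[X_1,\sigma]$ is the sum of the unit and of $[X_1,\psi]$. Therefore
$$[X_2,X_2]=\fib\bigl([X_1,X_1]\oplus[r,r]\to[X_1,r]\bigr)=1\oplus[X_1,\fib\psi].$$
By the definition of $N$, the composition $\fib\psi\to X_1\to N(r)$ has a canonical nullhomotopy, so $\fib\psi$ maps to $X_2$. Also $[X_2,\fib\psi]=[X_1,\fib\psi]$. Thus \eqref{sigma-eq} holds for $\fib\psi\to X_2$. After finitely many steps we reach $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{seed-prop}]
Let $\cC$ be the $\cR$-module generated by an exceptional pair $(E,E')$ of sort $0$ with $[E,E']=V_0V_1$. Let $D$ be the cone of the morphism $E\to E'$ given by the unit. The counit gives a morphism $V_0V_1V_0\to V_0$. It defines an object $S$ of sort $1$ with $[E,S]=[E',S]=V_0$, and the triangle identity says that $[D,S]=0$. The dual of the functional $[\cdot,S]$ is representable as $[S',\cdot]$, and then $[S',D]=0$.

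Both $S$ and $S'$ vanish modulo $\cI$. The object $V_0=[E,S]$ is a module over $[S,S]$, so it is a retract of $V_0[S,S]$. Hence $[S,S]$ generates $\cI$, and similarly so does $[S',S']$.

For $t\in\PP^1(\Q)$ let $u_t\in\cE$ be the tensor product with $\cO_t$. We have $u_t^\vee u_{t'}=0$ for $t\ne t'$. The objects $u_t^\vee u_t$ are nonzero and conjugate by automorphisms of $\PP^1$. Any nonzero object of $\cE$ generates the unit ideal, as one sees by multiplying it on both sides by exterior products. So the families $(Su_t)$ and $(S'u_t)$ can serve as the objects $S_m$ of Lemma \ref{fix-lem}.

Now take two orthogonal copies $\cC\times\cC$, indicated by superscripts, and consider the submodules
$$\cH_1=\langle D^{1},\ S'^{\,2}u_t\ (t\in\PP^1(\Q))\rangle,\qquad \cH_2=\langle D^{2},\ S^{1}u_t\ (t\in\PP^1(\Q))\rangle.$$
The listed generators of each $\cH_i$ are completely orthogonal to one another, and $[\cH_1,\cH_2]=0$. By \eqref{glue-eq}, a gluing inside one of the $\cH_i$ preserves this vanishing and does not change the other one.

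Modulo $\cI$ the objects $E,E'$ are completely orthogonal and $D=E[1]\oplus E'$. So $D$ generates $\cC/\cC\cI$, all submodules being thick. Hence the submodule generated by $D$ contains objects $X,X'$ that reduce to $E,E'$.

In each $\cH_i$ we apply Lemma \ref{fix-lem} to $X$ and get an exceptional object $\wt X$. Then we project $X'$ to the right orthogonal of $\wt X$, which does not change its reduction, and apply the Lemma to this projection, using new points $t$. The second series of gluings takes place inside the right orthogonal of $\wt X$, so it does not change $[\wt X,\cdot]$. In this way we obtain a proper module $\wt\cC$ with an exceptional collection of four objects that is full modulo $\cI$. Let $\cA^\natural$ be the quotient of $\wt\cC$ by these objects. It is proper, being equivalent to their orthogonal, and $\cA^\natural=\cA^\natural\cI$.

Put $\cA=\cA^\natural\otimes_\cE\cD$. It is generated by the objects $x\otimes d$, with internal Homs $\Hom_\cD(d,[x,x']d')\in\cN$. So it is proper and negligible, and $K_0(\cA)=0$ because $K_0(\cD)=0$. Since $\cD$ is a quotient of a category with a full exceptional collection by finitely many objects, $\cC\otimes_\cE\cD$ is finitely presented. Since $\cE$ is generated by exterior products, our gluings become finite bimodules over $\cN$. Hence $\cA$ is finitely presented.

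Finally, kill in $\wt\cC$ the objects $D^1,D^2$ and the finitely many objects $S^1u_t$, $S'^{\,2}u_t$ that were used. This kills all the adjoined arrows. So the result is a quotient of $\cA^\natural$, and it is equal to the quotient of $\cC\times\cC$ by the same objects. For an unused point $t$ the object $S^1u_t$ is right orthogonal to all of them. If $\omega(V)\ne0$ and $u_td\ne0$, then $S^1u_t\otimes d$ remains nonzero after base change along $\omega$. Thus $\cA_\omega$ has a nonzero quotient.
\end{proof}

We now pass to varieties. Let us say that a variety $X$ over $\Q$ \emph{contains an $I$-cube} if there is a fibre functor $\omega$ on $\cN_I$, nonzero on each variable in each sort, such that $(\cK_I)_\omega$ is generated by a part of a full exceptional collection in $D(X)$.

\bigskip
{\it Products of projective spaces}
\medskip

Let $X=\prod_i\PP^{n_i}$ with all $n_i>0$, and let $I$ be a set of factors. Send the $i$-th variable to $H^0(\PP^{n_i},\cO(1))$, and take the tensor product of these fibre functors. Then $\cO_S$ becomes the line bundle $\cO(\sum_{i\in S}H_i)$, where $H_i$ are the hyperplane classes. These bundles belong to the product of Beilinson's collections. So $X$ contains an $I$-cube.

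\bigskip
{\it Grassmannians}
\medskip

\begin{prop}\label{Grass-prop}
If $k\ge N$ and $n-k\ge N$, then $G(k,n)$ contains an $I$-cube with $I=\{1,\dots,N\}$.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the tautological bundle and $H=H^0(\mathcal U^*)$, so that $\dim H=n$. Kapranov's collection \cite{Ka} consists of the bundles $\Sigma^\lambda\mathcal U^*$, where $\lambda$ fits into the $k\times(n-k)$ rectangle. It is full and strong, and there are no morphisms from $\Sigma^\mu\mathcal U^*$ to $\Sigma^\nu\mathcal U^*$ unless $\mu\subset\nu$. In the latter case
$$\Hom(\Sigma^\mu\mathcal U^*,\Sigma^\nu\mathcal U^*)=(H^{\otimes m}\otimes S^{\nu/\mu})_{\mathfrak S_m},$$
where $m=|\nu/\mu|$ and $S^{\nu/\mu}$ is the skew Specht module. Adding the boxes in the order given by a tableau $T$ gives the composition map $x\mapsto x\otimes v_T$ from $H^{\otimes m}$. Here $(v_T)$ is Young's seminormal basis (see \cite{OV}).

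For $S\subset I$ let $E_S$ correspond to the staircase $(N-1,\dots,1,0)$ with one box added in each row $i\in S$. These boxes have contents $N+1-2i$. So the difference $d$ of two of the contents satisfies
\begin{equation}\label{content-eq}
2\le|d|\le n-2.
\end{equation}
If $T'$ is obtained from $T$ by an adjacent transposition $s$, then $v_{T'}$ is a nonzero multiple of $(s-1/d)v_T$. It follows that each $v_T$ generates the Specht module, which has dimension $m!$. So this module is free on $v_T$, and all the composition maps
$$\Hom(E_S,E_{S'})\otimes\Hom(E_{S'},E_{S''})\to\Hom(E_S,E_{S''}),\qquad S\subset S'\subset S'',$$
are isomorphisms. Thus tensoring with these spaces defines a commutative $I$-cube of functors on $\Perf(\Q)$. We have to extend it to an $\cN_I$-module.

A commutative square is a morphism of adjunctions if and only if its mate is invertible (see \cite[\S4]{Ha}). Adjoints of linear functors over a rigid base are linear. So, adding one variable at a time, we see that the extension exists if the iterated mates of every two-dimensional face are invertible.

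Let $P$ be the flip on $H\otimes H$. The commutativity isomorphism of a face is proportional to $P-1/d$, that is, to $P$ composed with Yang's matrix $\rho_d=1-P/d$. Passing to the next adjoint in one direction replaces $\rho$ by $(\rho^t)^{-1}$, where $t$ is the transposition in one tensor factor. The other direction gives the inverse operation. Put $Q=P^t$, so that $Q^2=nQ$. Up to nonzero scalars the operation acts by
$$1-\frac Pd\ \longmapsto\ 1+\frac{Q}{d-n}\ \longmapsto\ 1-\frac{P}{d-n}.$$
Therefore all iterated mates are invertible if $d\not\equiv0,\pm1$ modulo $n$. This holds by \eqref{content-eq}. The resulting fibre functor sends the enriched category of the $\cO_S$ to the category of the $E_S$.
\end{proof}

\bigskip
{\it Phantoms and conjugate collections}
\medskip

The objects in the next Lemma are modelled on Bondal's exceptional object in \cite{Ku}.

\begin{lem}\label{two-lem}
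Let $\cT=\langle\cP,\cQ\rangle$, where $\cP$ and $\cQ$ have full exceptional collections $(P_i)$ and $(Q_j)$, and where
$$\Hom(p,q)=\Hom(p,K_+q\oplus K_-q)$$
for two functors $K_\pm:\cQ\to\cP$. Let $K_-^*$ be the left adjoint of $K_-$. Assume that $\Hom(K_+q,K_-q')=0$ for all $q,q'$, and that $K_+K_-^*=0$. Put
$$\wt q=\cone(K_+q\to q),\qquad \wt p=\fib(p\to K_-^*p).$$
Then the objects $\wt Q_j$, followed by the objects $\wt P_i$, form a full exceptional collection.
\end{lem}

\begin{proof}
We have
$$\Hom(q',\wt q)=\Hom(q',q),\qquad\Hom(p,\wt q)=\Hom(p,K_-q).$$
By the first assumption the functor $q\mapsto\wt q$ is fully faithful, and by adjunction $\Hom(\wt p,\wt q)=0$. Dually, $\Hom(\wt p,p')=\Hom(p,p')$ and $\Hom(\wt p,q)=\Hom(p,K_+q)$. By the second assumption $p\mapsto\wt p$ is fully faithful. For $q=K_-^*p$ we have $\wt q=q$. So the collection generates every $p$, and then every $q$.
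\end{proof}

\begin{proof}[Proof of Theorem \ref{main-thm} and Corollary \ref{orbit-cor}]
Take $\cA$ from Proposition \ref{seed-prop}. The module $\cA'=\cA\otimes D(\PP^1)$ has the same properties. By Theorem \ref{emb-thm}, $\cA'_I$ is a quotient of $\cK_I$ for some $I$. It is proper, so it embeds into $\cK_I$ as a semiorthogonal component.

Suppose that $X$ contains an $I$-cube. After base change along $\omega$ and to $\C$, we get a nonzero semiorthogonal component of $D(X_\C)$. It is admissible by \cite{BK}. Its Grothendieck group is generated by the classes of objects of $\cA'$, so it is zero. This proves (i).

For (ii), let $F$ be a quadratic field and let $z\in\PP^1_\Q$ be a closed point with residue field $F$. Let $a$ be an object generating $\cA$, as in the proof of Theorem \ref{emb-thm}. Its image under every fibre functor with $\omega(V)\ne0$ is nonzero. Consider the finite bimodule
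$$\Phi=a[a,\cdot]\boxtimes(\cO_z\otimes\cdot)$$
on $\cA'$, and view it as an endofunctor of $\cK_I$. Choose $J$ for $\Phi$ by Proposition \ref{glue-prop}.

Suppose that $X$ contains an $(I\sqcup J)$-cube. After mutations we obtain a decomposition over $\Q$
$$D(X)=\langle\cP,\cQ,E_1,\dots,E_r\rangle,$$
where the $E_i$ are exceptional, and $\cP,\cQ$ are the base changes of the two copies of $\cK_I$. Over $F$ the point $z$ splits into two conjugate points $z_\pm$. The objects $a\boxtimes\cO_{z_\pm}$ give nonzero completely orthogonal objects $p_\pm\in\cP$, and likewise $q_\pm\in\cQ$. The gluing functor splits as $K_+\oplus K_-$, with
$$K_\pm=p_\pm\otimes H_\pm\otimes\Hom(q_\pm,\cdot)$$
for some nonzero graded vector spaces $H_\pm$. So Lemma \ref{two-lem} applies, and gives a full exceptional collection
$$((\wt Q_j),(\wt P_i),E_1,\dots,E_r)$$
defined over $F$.

Choose $j$ with $K_+Q_j\neq0$. The component of $\wt Q_j$ in $\cP$ is a nonzero sum of shifts of $p_+$. For the conjugate object it is a sum of shifts of $p_-$. These are orthogonal, so $\wt Q_j$ is not isomorphic to a shift of its conjugate. Thus the stabilizer of the collection in $\Aut(\C)$, up to shifts, is exactly $\Aut(\C/F)$.

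Mutations and shifts do not change this stabilizer. Neither do autoequivalences. Indeed, by \cite{BO} they are generated by shifts, line bundles and automorphisms of $X$. All line bundles are defined over $\Q$, every component of $\Aut(X)$ has a rational point, and the identity component fixes every exceptional object by rigidity (cf.\ \cite[Lemma 2.2]{Po}). The stabilizer of the standard collection is the whole of $\Aut(\C)$.

Taking $F=\Q(\sqrt{-1})$ and $N=|I\sqcup J|$, we obtain the Theorem. Taking $m$ different quadratic fields and the largest of the corresponding values of $N$, we obtain the Corollary.
\end{proof}

\end{document}
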